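\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\sln}{sl}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\newcommand{\xist}{\xi_{st}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Legendrian ribbons and the transverse knots which bound them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an isotopy between two Legendrian ribbons in the standard contact $3$--sphere, during which only the boundary is required to stay transverse, can be replaced by an isotopy through ribbons. Legendrian invariants of curves on a ribbon can therefore be used to distinguish transverse knots. As a consequence, Whitehead doubling is a bijection from unoriented Legendrian knots to transverse Whitehead doubles of self--linking number $1$.
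\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a transverse link in a tight contact $3$--manifold $(Y,\xi)$, and let $F$ be a connected Seifert surface for $T$. The Bennequin--Eliashberg inequality $\sln(T)\le-\chi(F)$ is an equality whenever $F$ is a \emph{ribbon}, meaning that some contact form $\alpha$ satisfies $d\alpha>0$ on $F$ and $\alpha>0$ on $\partial F$. Pages of open books and ribbons of Legendrian graphs are the basic examples. In $(S^3,\xist)$ the transverse knots which bound ribbons are the closures of strongly quasipositive braids \cite{BI,Hay}. Iida and Suzuki \cite{IS} recently showed that every knot type for which the inequality is sharp contains such a knot.

Ozsv\'ath and Stipsicz \cite{OS} proved that many twist knots, and further two--bridge knots, have non--isotopic transverse representatives of maximal self--linking number. They used the knot Floer invariant of \cite{LOSS}, its behaviour under contact $(+1)$--surgery, and the action of the mapping class group. Their twist knots are doubles of Legendrian unknots, and the corresponding ribbons are easy to tell apart, since they carry Legendrian curves with different rotation numbers. The difficulty is that a transverse isotopy of the boundary drags the surface through positions in which it is no longer a ribbon, and there the Legendrian curves disappear.

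Our main result says that no information is lost in this way, for any ribbon.

\begin{thm}\label{t:main}
Let $(Y,\xi)$ be a closed, tight contact $3$--manifold and $F$ a compact, connected, oriented surface with boundary. Suppose that $f_t\colon F\to Y$ $(0\le t\le1)$ is an isotopy of embeddings, that every $f_t(\partial F)$ is a transverse link, and that $f_0(F)$ and $f_1(F)$ are ribbons. Then, after isotopies of $f_0$ and $f_1$ through ribbons, there is a contactomorphism $g$, smoothly isotopic to the identity, with $g\circ f_0=f_1$. If $(Y,\xi)=(S^3,\xist)$, then $f_0$ and $f_1$ are isotopic through ribbons.
\end{thm}

A non--separating simple closed curve $c$ on a ribbon $R$ has a Legendrian realization $L_c(R)$, which does not change when $R$ moves through ribbons. So we obtain:

\begin{cor}\label{c:curves}
In the situation of Theorem~\ref{t:main}, with $(Y,\xi)=(S^3,\xist)$, the Legendrian realizations of $f_0(c)$ and $f_1(c)$ are Legendrian isotopic for every non--separating curve $c\subset F$. If a knot has a unique minimal genus Seifert surface up to isotopy rel boundary, then two ribbons with boundaries in this knot type are isotopic through ribbons if and only if their boundaries are transversely isotopic. \qed
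\end{cor}

Thus any Legendrian invariant can be used to distinguish transverse knots. This includes invariants which do not survive stabilization, such as the Chekanov--Eliashberg algebra \cite{Ch}.

In fact, all of Legendrian knot theory appears inside transverse knot theory. For an unoriented knot $K$ and an integer $t$, let $D(K,t)$ be the $t$--twisted Whitehead double of $K$ with positive clasp. If $L$ is a Legendrian representative of $K$ with $\tb(L)=t$, we can plumb a positive Hopf band to the annular ribbon of $L$. The boundary $W(L)$ of the resulting ribbon is a transverse representative of $D(K,t)$ with self--linking number $1$.

\begin{thm}\label{t:double}
For every knot $K\subset S^3$ and every integer $t$, the assignment $L\mapsto W(L)$ is a bijection from the unoriented Legendrian representatives of $K$ with $\tb=t$, up to Legendrian isotopy, to the transverse representatives of $D(K,t)$ with $\sln=1$, up to transverse isotopy.
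\end{thm}

When $K$ is the unknot, the doubles are the twist knots of \cite{OS}. We recover both the lower bound proved there and the exact count of Etnyre, Ng and V\'ertesi \cite{ENV}, without Floer homology. For other companions we find transverse knots which the Floer--theoretic method does not separate.

\begin{cor}\label{c:floer}
For every $N$ there is a genus one knot type containing $N$ pairwise non--isotopic transverse knots with $\sln=1$, whose exteriors have the same contact class in sutured Floer homology (under suitable diffeomorphisms).
\end{cor}

The transverse invariants of \cite{LOSS} are obtained from this class by gluing maps \cite{SV,EVZ}.

\begin{rem}
For fibered links, Etnyre and Van Horn-Morris \cite{EVHM} analyzed the transverse representatives with $\sln=-\chi$, following the treatment of closed surfaces by Honda, Kazez and Mati\'c \cite{HKMhyp}. Etnyre and V\'ertesi \cite{EV} classified Legendrian Whitehead patterns, and treated satellites whose companions are uniformly thick and Legendrian simple. Theorem~\ref{t:double} needs no hypothesis on the companion, but it concerns only $\sln=1$. For recent work on double twist knots see \cite{FV}.
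\end{rem}

Theorem~\ref{t:main} is deduced from a uniqueness theorem for convex decompositions. A dividing set is \emph{$\partial$--parallel} if each of its components is an arc cutting off a half--disk which contains no other component.

\begin{thm}\label{t:glue}
Let $\xi_0$ and $\xi_1$ be tight contact structures on a compact oriented $3$--manifold $X$ which agree near the convex boundary $\partial X$. Let $F\subset X$ be a connected, properly embedded surface with non--empty Legendrian boundary. Suppose that $F$ is convex for both structures, with the same $\partial$--parallel dividing set, and that this set meets every component of $\partial F$. Then $\xi_0$ and $\xi_1$ are isotopic rel $\partial X$ if and only if their restrictions to the manifold obtained by cutting $X$ along $F$ are isotopic.
\end{thm}

Such decompositions were studied by Colin \cite{Co2} and by Honda, Kazez and Mati\'c \cite{HKMcdt} for universally tight structures, and in \cite{HKMsfh} from the point of view of Floer homology. Theorem~\ref{t:glue} concerns the contact structure on the cut manifold itself, and it assumes neither universal tightness nor non--vanishing of an invariant.

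The proof uses the discretization of isotopies of Colin and Honda \cite{Co1,Ho2}. As $F$ moves, its negative region acquires and loses annuli. The layers which remove an annulus turn out to have one--sided inverses. Two such removals can therefore be compared algebraically, even when the corresponding bypasses intersect. The use of such inverses is modelled on Honda's treatment of non--rotative layers on a torus \cite{Ho3}. A version of Newman's diamond lemma \cite{Ne} then shows that removing as many annuli as possible leads to a unique result, see Theorem~\ref{t:normal}.

Section~\ref{s:prelim} fixes notation and collects the facts we need about bypasses. The layers which remove annuli are constructed in Section~\ref{s:layers}. In Section~\ref{s:normal} we prove Theorems~\ref{t:glue} and~\ref{t:main}, and Section~\ref{s:doubles} treats Whitehead doubles.

\section{Preliminaries}\label{s:prelim}

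We use convex surface theory as in \cite{Gi,Ho1}. In particular we use flexibility, Legendrian realization, edge rounding, and Giroux's criterion: a convex surface other than a sphere has a tight neighbourhood exactly when no dividing curve is contractible. Contact structures are cooriented. On a manifold with convex boundary they are considered up to isotopy preserving the dividing set. By flexibility, this gives the same classification as fixing a characteristic foliation.

\subsection{Extremal dividing sets and layers}

Let $F$ be a compact, connected, oriented surface with non--empty boundary. Each boundary circle is divided into a positive even number of intervals, alternately positive and negative. Let $n$ be the total number of negative intervals.

Let $\Gamma$ be a dividing set with these boundary data and with no contractible closed curve, and let $R_\pm$ be its regions. Each disk component of $R_-$ contains a negative interval, so $\chi(R_-)\le n$. We call $\Gamma$ \emph{extremal} if equality holds. In this case $R_-$ consists of $n$ half--disks and some non--contractible annuli in the interior of $F$. We write $|\Gamma|$ for the number of annuli, and $\Gamma-A$ for the result of erasing the annulus $A$. The extremal dividing set without annuli is denoted by $\Gamma_0$. Isotopic dividing sets will be identified. This is unambiguous, since the space of dividing sets isotopic to a given extremal one is simply connected.

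A \emph{layer} $\lambda\colon\Gamma\to\Gamma'$ is a contact structure on $F\times[0,1]$ which is invariant in the $[0,1]$--direction near $\partial F\times[0,1]$, and for which $F\times\{0\}$ and $F\times\{1\}$ are convex with Legendrian boundary and dividing sets $\Gamma$ and $\Gamma'$. We say that $\lambda$ lies \emph{in front of} $\Gamma$ and \emph{behind} $\Gamma'$. Layers are composed by stacking, read from right to left, and an equation between layers means that they are isotopic. The invariant layer is denoted by $1$. It is tight when $\Gamma$ is extremal. We use the same notation when a layer is attached to any contact manifold which has $F$ in its boundary.

\subsection{Bypasses}

An \emph{attaching arc} $\delta$ is an embedded arc meeting $\Gamma$ in its two end points and in one further point, its \emph{centre}. The centre divides it into halves $\delta_\pm\subset R_\pm$. Attaching a bypass along $\delta$ from the front gives a layer $\beta_\delta$ starting at $\Gamma$. Attaching it from the back gives a layer $\beta^\vee_\delta$ ending at $\Gamma$. These layers depend only on the isotopy class of $\delta$ among attaching arcs. A contact manifold in front of $\Gamma$ \emph{admits} the bypass along $\delta$ if it can be written as $\zeta\beta_\delta$, and similarly for one behind $\Gamma$.

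We need the following standard facts \cite{Ho1,Ho2,HKMpin}.

\begin{enumerate}
\item[(B1)] The new negative region is obtained by cutting $R_-$ along $\delta_-$ and adding a band along $\delta_+$. The band joins the end point of $\delta_+$ to one side of the cut. We call this the \emph{live} side of $\delta_-$, and the other one the \emph{free} side. If we walk along $\delta_-$ from the centre, the live side is always on the same hand for a front bypass, and on the opposite hand for a back bypass.

\item[(B2)] Suppose that $\delta_-$ and an arc of $\Gamma$ bound a disk $D\subset R_-$, and that the end point of $\delta_+$ is not on $\partial D$. If $D$ is on the live side, the bypass is \emph{trivial} and its layer is $1$. If $D$ is on the free side, the bypass creates a contractible dividing curve.

\item[(B3)] Bypasses along disjoint arcs commute, from whichever sides they are attached. For instance $\beta_\delta\beta^\vee_{\delta'}=\beta^\vee_{\delta'}\beta_\delta$, where on the right each arc is regarded on the dividing set produced by the other.

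\item[(B4)] The layer $\beta_\delta\colon\Gamma\to\Gamma'$ is also a back bypass for $\Gamma'$, along an arc whose negative half crosses the band of (B1).

\item[(B5)] Let $\Delta$ be a convex disk with at least two dividing arcs, whose Legendrian boundary lies on a convex surface. An outermost dividing arc of $\Delta$ surrounds one point of the dividing set of the surface, and yields a bypass along the subarc of $\partial\Delta$ centred at that point. The bypass is a half--disk bounded by the attaching arc and a second Legendrian arc. Along the second arc the contact planes do not twist relative to the half--disk.
\end{enumerate}
Statements (B1) and (B2) also hold with the two signs exchanged.

\subsection{Ribbons and transverse links}\label{ss:ribbons}

The characteristic foliation of a ribbon is given by a Liouville form, and by flexibility any deformation of this form is realized by an isotopy through ribbons. A non--separating curve $c$ is Legendrian for some Liouville form, and the forms with this property make up a convex set. Hence the Legendrian knot $L_c(R)$ is well defined, and is unchanged by isotopies through ribbons (compare \cite[Theorem~2.7]{LOSS}).

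Let $T=\partial F$ be a transverse link. Each component has a tube
\[
(S^1\times D^2,\ \ker(d\theta+r^2d\varphi)),
\]
which we frame so that the annulus $\{\varphi=0\}$ induces the framing given by $F$. For large $k$ the tube contains a solid torus around its core whose boundary is convex, with two dividing curves of slope $-k$. Let $N(T)$ be the union of these solid tori, and let $X$ be the closure of its complement. We regard $F$ as a convex surface in $X$ whose boundary consists of ruling curves. Then
\[
\sln(T)=-\chi(F)-2\bigl(n-\chi(R_-)\bigr).
\]
So in a tight manifold, $\sln(T)=-\chi(F)$ holds exactly when the dividing set is extremal. If $F$ is a ribbon which agrees with $\{\varphi=0\}$ in the tubes, then a fixed modification inside the tubes turns it into a convex surface with dividing set $\Gamma_0$; see \cite{EVHM}.

\section{The effect of a bypass on an extremal dividing set}\label{s:layers}

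Let $\Gamma$ be extremal and let $\gamma$ be one of its closed curves. Write $A_\gamma$ for the negative annulus and $P_\gamma$ for the component of $R_+$ next to $\gamma$. Write $\bar\gamma$ for the other boundary curve of $A_\gamma$. Two distinct closed curves are \emph{adjacent} if they cobound an annular component of $R_+$ or of $R_-$.

\begin{defn}
An attaching arc $\delta$ is \emph{essential at $\gamma$} if its centre is on $\gamma$, the half $\delta_-$ crosses $A_\gamma$ to $\bar\gamma$, and $\delta_+$ does not bound a disk together with an arc of $\gamma$. It is \emph{reducing} if moreover $\delta_+$ does not end on $\partial A_\gamma$. The curve $\gamma$ is \emph{accessible} if there is a reducing arc at $\gamma$.
\end{defn}

Since $F$ is connected and has boundary, $\gamma$ fails to be accessible exactly when $\partial P_\gamma=\gamma$. In that case $\gamma$ separates $F$, and $P_\gamma$ has positive genus. Of two adjacent curves at least one is accessible, and both are if they cobound a positive annulus.

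We will attach to every closed curve $\gamma$ two layers
\[
\rho_\gamma\colon\Gamma\to\Gamma-A_\gamma
\qquad\text{and}\qquad
\iota_\gamma\colon\Gamma-A_\gamma\to\Gamma .
\]
Each statement below has a mirror image, in which front and back are exchanged, $\rho$ and $\iota$ are exchanged, and compositions are reversed. The mirror image has the same proof, and we use it freely.

By (B1), a bypass along a reducing arc turns $A_\gamma$ into a \emph{finger}: a strip with a free tip, whose other end is attached to another component of $R_-$. The new dividing set is therefore $\Gamma-A_\gamma$. For accessible $\gamma$ we set $\rho_\gamma=\beta_\delta$ and $\iota_\gamma=\beta^\vee_\delta$, where $\delta$ is reducing at $\gamma$.

\begin{lem}\label{l:access}
Let $\gamma$ be accessible.
\begin{enumerate}
\item The layers $\rho_\gamma$ and $\iota_\gamma$ do not depend on the reducing arc.
\item If $\gamma'$ is accessible and adjacent to $\gamma$, then $\rho_\gamma\iota_{\gamma'}=1$.
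\item The layer $\rho_\gamma\iota_\gamma$ is overtwisted.
\end{enumerate}
\end{lem}

\begin{proof}
Attach a front bypass along a reducing arc $\delta$ at $\gamma$. The finger starts at the live side of $\delta_-$ and runs once around $A_\gamma$. Let $\delta'$ be a reducing arc at $\gamma$ or at $\bar\gamma$, disjoint from $\delta$. Then $\delta'_-$ cuts off the tip of the finger, and $\delta'_+$ does not end on the tip.

Suppose that $\delta'$ is centred on $\gamma$ and attached from the front, or centred on $\bar\gamma$ and attached from the back. By (B1) the live sides of $\delta$ and $\delta'$ face in the same direction around $A_\gamma$. So the tip is on the live side of $\delta'$, and $\delta'$ has become trivial. In the same way $\delta$ becomes trivial after $\delta'$ is attached. By (B3), this proves (1) for disjoint arcs, and (2) for $\gamma'=\bar\gamma$. When $\gamma$ and $\gamma'$ cobound a positive annulus, (2) follows from the same argument with the signs exchanged.

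If $\delta'$ is centred on $\gamma$ and attached from the back, then the tip is on its free side. By (B2) and (B3), the layer $\rho_\gamma\iota_\gamma$ contains a convex surface with a contractible dividing curve. This proves (3).

To finish (1), let $\delta$ and $\delta'$ be any two reducing arcs at $\gamma$. Their negative halves can be separated by sliding end points along $\bar\gamma$. If the positive halves meet, follow $\delta_+$ from its centre to its first point on $\delta'_+$, and then run alongside $\delta'_+$ to its end. This gives a reducing arc which is disjoint from $\delta'$ and meets $\delta$ fewer times. Now use induction.
\end{proof}

The first step of the next proof is the bypass rotation of \cite{HKMpin}.

\begin{lem}\label{l:rotate}
If a contact manifold admits a bypass along one essential arc at $\gamma$, then it admits a bypass along every essential arc at $\gamma$.
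\end{lem}

\begin{proof}
For disjoint essential arcs at $\gamma$, write $\delta\succ\delta'$ if $\delta'_-$ is a close parallel copy of $\delta_-$ on its free side. After $\delta$ is attached, $\delta'_-$ cuts off a thin disk on its live side, so $\delta'$ is trivial. By (B3), the layer $\beta_\delta$ admits the bypass along $\delta'$.

Let $P=P_\gamma$. If $\delta_+$ separates $P$, then neither side is a disk. So each side contains an arc which starts next to the centre of $\delta$ and does not separate $P$. This gives $\delta''\succ\delta\succ\delta'$ with $\delta''_+$ and $\delta'_+$ non--separating. It therefore suffices to compare arcs whose positive halves do not separate $P$.

If $\gamma$ is accessible and $P-\delta_+$ is connected, there are reducing arcs $\delta''$ and $\delta'$ with $\delta''\succ\delta\succ\delta'$. Lemma~\ref{l:access}(1) completes the proof in this case.

Suppose that $\partial P=\gamma$. An essential arc at $\gamma$ is then determined by its positive half, together with a choice of one end of that half as the centre. Call two arcs in $P$ \emph{dual} if they are disjoint and their ends are linked on $\gamma$. The four ends of a dual pair give four attaching arcs. Taken in their cyclic order along $\gamma$, these form a cycle for the relation $\succ$. So if one of the four bypasses is admitted, all are.

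Finally, any two non--separating arcs of $P$ are joined by a chain in which consecutive arcs are dual. Indeed, the mapping class group of $P$ acts transitively on non--separating arcs. Moreover there is an arc which meets just one of the Humphries curves, in a single point, so that each Humphries generator fixes this arc or takes it to a dual one.
\end{proof}

We say that a contact manifold in front of $\Gamma$ (or behind $\Gamma$) is \emph{reducible at $\gamma$} if it admits the bypasses along the essential arcs at $\gamma$.

Now suppose that $\gamma$ is not accessible. Fix an essential arc $\delta$ at $\gamma$ with $\delta_+$ non--separating in $P_\gamma$. By (B1), the layer $\beta_\delta$ replaces $A_\gamma$ by an annulus $A'$ which does not separate $F$. So both boundary curves of $A'$ are accessible.

By (B4), $\beta_\delta$ is a back bypass along an arc which crosses $A'$ and is centred on some $\gamma'\subset\partial A'$. This arc is essential. Otherwise, by (B2), the bypass would be trivial or would create a contractible curve. Lemma~\ref{l:rotate} now gives $\beta_\delta=\iota_{\gamma'}\rho$ for some layer $\rho$, and Lemma~\ref{l:access}(2) gives $\rho=\rho_{\bar\gamma'}\beta_\delta$. We define $\rho_\gamma=\rho$, so that
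\begin{equation}\label{e:inacc}
\beta_\delta=\iota_{\gamma'}\rho_\gamma,\qquad \rho_\gamma=\rho_{\bar\gamma'}\beta_\delta .
\end{equation}
The layer $\iota_\gamma$ is defined by the mirror image of this construction.

\begin{lem}\label{l:inverse}
Let $\gamma$ be any closed curve of $\Gamma$.
\begin{enumerate}
\item A contact manifold in front of $\Gamma$ is reducible at $\gamma$ if and only if it has the form $\zeta\rho_\gamma$.
\item If $\gamma'$ is adjacent to $\gamma$, then $\rho_\gamma\iota_{\gamma'}=1$. In particular $\rho_\gamma\iota_{\bar\gamma}=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma~\ref{l:rotate}, together with \eqref{e:inacc} when $\gamma$ is not accessible.

For (2), by Lemma~\ref{l:access} and symmetry it remains to show that $\rho_\gamma\iota_{\bar\gamma}=1$ when $\gamma$ is not accessible. We keep the notation of \eqref{e:inacc}. The annulus $A'$ consists of the band along $\delta_+$ and the part of $A_\gamma$ between the live side of $\delta_-$ and the end point of $\delta_+$. Choose a reducing arc $\delta''$ at $\bar\gamma$ which crosses this part of $A_\gamma$, and attach it from the back.

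After $\delta''$ is attached, $\delta_-$ cuts off the tip of the finger on its live side, and $\delta_+$ does not end on this tip. So $\delta$ is trivial. After $\delta$ is attached, $\delta''$ is a reducing arc at some curve $\gamma''\subset\partial A'$. By (B3),
\[
\iota_{\gamma'}\,\rho_\gamma\iota_{\bar\gamma}=\beta_\delta\iota_{\bar\gamma}=\iota_{\gamma''}.
\]
If $\gamma''=\bar\gamma'$, composing with $\rho_{\gamma'}$ makes the left side overtwisted and the right side equal to $1$, which is impossible. Hence $\gamma''=\gamma'$, and composing with $\rho_{\bar\gamma'}$ gives $\rho_\gamma\iota_{\bar\gamma}=1$.
\end{proof}

\begin{lem}\label{l:persist}
Let $\gamma$ and $\gamma'$ be distinct closed curves of $\Gamma$ which are not adjacent. Then $\rho_{\gamma'}\rho_\gamma$ and $\rho_{\gamma'}\iota_\gamma$ are reducible at $\gamma'$, as layers in front of $\Gamma$ and of $\Gamma-A_\gamma$ respectively.
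\end{lem}

\begin{proof}
The two curves lie on different negative annuli. Let $\delta$ be a reducing arc at $\gamma$ if there is one, and otherwise the arc used to define $\rho_\gamma$ or $\iota_\gamma$. Let $\Gamma''$ be the result of attaching a bypass along $\delta$, from either side. We claim that some arc $\delta'$, disjoint from $\delta$, is essential at $\gamma'$ for both $\Gamma$ and $\Gamma''$.

Suppose that $\delta_+$ does not end on $\gamma'$. Then the bypass does not alter $\gamma'$, and any essential arc at $\gamma'$ disjoint from $\delta$ will do. Such an arc exists. This is clear if $P_{\gamma'}\ne P_\gamma$. Otherwise $\delta_+$ joins different boundary components of $P_\gamma$, and we can run from $\gamma'$ to $\gamma$ in its complement.

Suppose that $\delta_+$ ends on $\gamma'$. Let $\delta'_+$ start on $\gamma'$, run alongside $\delta_+$, go around $\gamma$, and return on the other side of $\delta_+$. Together with the two complementary arcs of $\gamma'$ it forms a copy of $\gamma$ and a band sum of $\gamma$ and $\gamma'$. Both are non--contractible, because $P_\gamma$ is not an annulus. The bypass only adds a finger to $\gamma'$, which does not change these homotopy classes. This proves the claim.

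By (B3) and Lemma~\ref{l:rotate}, if $\zeta$ is reducible at $\gamma'$, then so is the result of attaching the layer of $\delta$ behind it. This applies both to $\zeta\beta_\delta$ and to $\zeta\beta_\delta^\vee$, and proves the lemma when $\gamma$ is accessible.

If $\gamma$ is not accessible, then by \eqref{e:inacc} each of $\rho_\gamma$ and $\iota_\gamma$ consists of two such bypasses. The intermediate annulus is non--separating and lies in $P_\gamma\cup A_\gamma$, so it is not parallel to $\gamma'$. We may therefore apply the argument twice.
\end{proof}

The next lemma will be used both for layers and for knot exteriors. Let $Z$ be a contact manifold which lies in front of a copy $F^+$ of $F$ and behind a copy $F^-$, with extremal dividing sets $\Gamma$ and $\Gamma'$. Suppose that the rest of $\partial Z$ consists of annuli joining $\partial F^+$ to $\partial F^-$. Suppose also that, after rounding edges, the dividing arcs join up into a multicurve $m$ with one component parallel to each component of $\partial F$. This holds for a layer. It also holds for the exterior of a transverse link, as in Subsection~\ref{ss:ribbons}, cut open along $F$.

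A \emph{product disk} is a disk $\Delta\subset Z$ whose boundary consists of essential arcs $a\subset F^+$ and $a'\subset F^-$ and two arcs crossing the annuli. We arrange that $\partial\Delta$ meets $m$ twice and meets the closed curves of $\Gamma$ and $\Gamma'$ minimally, in $i(a,\Gamma)$ and $i(a',\Gamma')$ points. Then we make $\Delta$ convex with Legendrian boundary.

\begin{lem}\label{l:disk}
Suppose that $Z$ is tight and is not reducible at any closed curve of $\Gamma$ or $\Gamma'$. Then $i(a,\Gamma)=i(a',\Gamma')$. The dividing set of $\Delta$ consists of $i(a,\Gamma)+1$ parallel arcs, each separating the two points of $m\cap\partial\Delta$.
\end{lem}

\begin{proof}
There are no closed dividing curves on $\Delta$, and we may assume that there are at least two arcs. Suppose that an outermost arc surrounds a point on a closed curve $\gamma$ of $\Gamma$. By (B5) there is a bypass centred on $\gamma$. If its attaching arc ends on $m$, we slide this end along $m$ until the arc lies in $F^+$. The attaching arc is essential, because $a$ is in minimal position. This contradicts the hypothesis, and the same applies to $\Gamma'$.

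So the only outermost arcs are the two which surround the points of $m\cap\partial\Delta$. Hence all the arcs are parallel. Counting their end points on the two sides of $\partial\Delta$ gives the equality.
\end{proof}

\begin{prop}\label{p:factor}
Every tight layer between extremal dividing sets has the form $\iota_1\cdots\iota_p\,\rho_q\cdots\rho_1$ with $p,q\ge0$, where each $\iota_j$ is some $\iota_\gamma$ and each $\rho_j$ is some $\rho_\gamma$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:inverse}(1) and induction on $|\Gamma|+|\Gamma'|$, it suffices to show that a tight layer $\lambda\colon\Gamma\to\Gamma'$ which is not reducible at either end equals $1$.

First we check that the layer $1$ is not reducible. Suppose that $1=\zeta\rho_\gamma$ with $\gamma$ accessible. Then $1=\rho_{\bar\gamma}\iota_\gamma=\rho_{\bar\gamma}\zeta\rho_\gamma\iota_\gamma$ would be overtwisted. If $\gamma$ is not accessible, then $1=\zeta\rho_\gamma$ gives $\zeta=\iota_{\bar\gamma}$. So $1$ would be reducible from the other end at the accessible curve $\bar\gamma$, which is excluded in the same way.

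Apply Lemma~\ref{l:disk} to the disks $a\times[0,1]$ in $\lambda$. It shows that the closed curves of $\Gamma$ and of $\Gamma'$ have the same intersection number with every essential arc $a$. Hence $\Gamma=\Gamma'$. Now choose disjoint arcs cutting $F$ into a disk. By Lemma~\ref{l:disk}, the corresponding product disks have the same dividing sets for $\lambda$ as for $1$. They cut $F\times[0,1]$ into a ball, on which a tight structure with given convex boundary is unique \cite{El}. So $\lambda=1$.
\end{proof}

\section{Normal forms}\label{s:normal}

Let $X$ be a compact oriented $3$--manifold with a fixed contact structure near its convex boundary. Let $F\subset X$ be a connected, properly embedded surface with non--empty Legendrian boundary, each component of which meets the dividing set of $\partial X$. We may assume that $\partial X$ is ruled by parallel copies of $\partial F$ near $\partial F$.

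A tight contact structure on $X$ is \emph{extremal} if some convex surface isotopic to $F$ rel boundary has an extremal dividing set. The number $\chi(R_-)$ is determined by the relative Euler class, so every such convex surface then has an extremal dividing set.

Let $M$ be $X$ cut along $F$. It lies in front of one copy $F^+$ of $F$ and behind another copy $F^-$. We write $\zeta\colon\Gamma\to\Gamma'$ for a contact structure on $M$ with dividing sets $\Gamma$ on $F^+$ and $\Gamma'$ on $F^-$. It can be composed with layers on both sides.

\begin{defn}
A \emph{state} is an isotopy class of contact structures $\sigma\colon\Gamma\to\Gamma$ on $M$, with $\Gamma$ extremal, which glues up to a tight structure on $X$. Its \emph{complexity} is $|\Gamma|$. A \emph{move} replaces a state $\zeta\lambda$ by $\lambda\zeta$, or conversely, where $\lambda$ is a layer between extremal dividing sets. The moves
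\[
\zeta\rho_\gamma\longrightarrow\rho_\gamma\zeta
\qquad\text{and}\qquad
\iota_\gamma\zeta\longrightarrow\zeta\iota_\gamma
\]
are called \emph{reductions}. A state is \emph{reduced} if no reduction applies to it.
\end{defn}

A reduction lowers the complexity by one. By Lemma~\ref{l:inverse}(1), a state is reduced exactly when it is not reducible at any closed curve of $F^+$ or $F^-$.

\begin{lem}\label{l:moves}
Two states glue up to contact structures which are isotopic rel $\partial X$ if and only if they are related by a sequence of moves. Two states related by a single move can be taken to a common state by reductions.
\end{lem}

\begin{proof}
The first statement is isotopy discretization \cite{Co1,Ho2}. A move pushes $F$ across a layer, so it does not change the contact structure on $X$.

Conversely, by Gray's theorem an isotopy of contact structures can be viewed as an isotopy of $F$ in a fixed contact manifold. Subdivide it into steps so short that the surfaces at both ends of a step lie behind a common parallel surface. We may perturb all these surfaces to be convex with Legendrian boundary. Their dividing sets are extremal, so each step consists of two moves.

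For the second statement, the layer $\lambda$ of a move lies in a tight manifold. Write it as in Proposition~\ref{p:factor}. Then both $\zeta\lambda$ and $\lambda\zeta$ reduce to $\rho_q\cdots\rho_1\,\zeta\,\iota_1\cdots\iota_p$.
\end{proof}

\begin{lem}\label{l:peak}
If $\sigma\to\sigma_1$ and $\sigma\to\sigma_2$ are reductions, then $\sigma_1$ and $\sigma_2$ are related by moves between states of complexity smaller than that of $\sigma$.
\end{lem}

\begin{proof}
Suppose first that the reductions take place on opposite sides, so that
\[
\sigma=\zeta_1\rho_\gamma=\iota_{\gamma'}\zeta_2 .
\]
Put $\eta=\zeta_2\iota_{\bar\gamma}$. By Lemma~\ref{l:inverse}(2),
\[
\zeta_1=\sigma\iota_{\bar\gamma}=\iota_{\gamma'}\eta
\qquad\text{and}\qquad
\zeta_2=\rho_{\bar\gamma'}\sigma=\rho_{\bar\gamma'}\zeta_1\rho_\gamma=\eta\rho_\gamma .
\]
So $\sigma_1=(\rho_\gamma\iota_{\gamma'})\eta$ and $\sigma_2=\eta(\rho_\gamma\iota_{\gamma'})$ differ by one move.

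By symmetry, it remains to consider
\[
\sigma=\zeta_1\rho_\gamma=\zeta_2\rho_{\gamma'},\qquad
\sigma_1=\rho_\gamma\zeta_1,\qquad \sigma_2=\rho_{\gamma'}\zeta_2 .
\]
If $\gamma=\gamma'$, then $\zeta_1=\sigma\iota_{\bar\gamma}=\zeta_2$, and so $\sigma_1=\sigma_2$.

The curves $\gamma$ and $\gamma'$ cannot be adjacent. If they were, we could assume that $\gamma'$ is accessible. Then
\[
\zeta_1=\sigma\iota_{\gamma'}=\zeta_2\rho_{\gamma'}\iota_{\gamma'}
\]
would be overtwisted by Lemma~\ref{l:access}(3), although it is contained in $\sigma$.

So suppose that $\gamma$ and $\gamma'$ are distinct and not adjacent. It is impossible that $\bar\gamma$ is adjacent to $\gamma'$ and also $\bar\gamma'$ is adjacent to $\gamma$, since four annuli would then close up to a torus. Exchanging the two curves if necessary, we assume that $\bar\gamma$ is not adjacent to $\gamma'$.

By Lemma~\ref{l:persist}, $\zeta_1=\sigma\iota_{\bar\gamma}=\zeta_2\rho_{\gamma'}\iota_{\bar\gamma}$ is reducible at $\gamma'$. Write $\zeta_1=\eta\rho_{\gamma'}$. By the same lemma, $\rho_{\gamma'}\rho_\gamma=\lambda\rho_{\gamma'}$ for some layer $\lambda$. Therefore $\sigma=\eta\lambda\rho_{\gamma'}$, and composing with $\iota_{\bar\gamma'}$ gives $\zeta_2=\eta\lambda$. We now have two moves
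\[
\sigma_1=\rho_\gamma\,\eta\,\rho_{\gamma'}
\ \longleftrightarrow\
\rho_{\gamma'}\rho_\gamma\,\eta=\lambda\rho_{\gamma'}\eta
\ \longleftrightarrow\
\rho_{\gamma'}\eta\lambda=\sigma_2 .
\]
The complexity of the middle state is two less than that of $\sigma$.
\end{proof}

\begin{thm}\label{t:normal}
Every extremal tight contact structure on $X$ is obtained, up to isotopy rel $\partial X$, by gluing up exactly one reduced state.
\end{thm}

\begin{proof}
We claim that all maximal sequences of reductions starting at a state $\sigma$ end at the same state $\mathrm{red}(\sigma)$. Suppose that this holds for all states of complexity less than $k$. By the second part of Lemma~\ref{l:moves}, $\mathrm{red}$ is unchanged by moves between such states. If $\sigma$ has complexity $k$, then Lemma~\ref{l:peak} shows that $\mathrm{red}$ takes the same value on all states obtained from $\sigma$ by one reduction. The claim follows by induction.

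Now $\mathrm{red}$ is defined on all states and is unchanged by all moves. The theorem follows from the first part of Lemma~\ref{l:moves}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:glue}]
Orient $F$ so that the half--disks are negative. Then the dividing set is $\Gamma_0$, so the restrictions of $\xi_0$ and $\xi_1$ to $M$ are reduced states. Apply Theorem~\ref{t:normal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A transverse isotopy extends to an ambient contact isotopy. So we may assume that $f_t(\partial F)=T$ for all $t$. Choose tubes around $T$ as in Subsection~\ref{ss:ribbons}. By isotopies through ribbons supported near $T$, we make $f_0$ and $f_1$ agree with the annuli $\{\varphi=0\}$ there.

The family $f_t$ may rotate the surface some number of times around a component of $T$. Rotations of a tube are contact isotopies, which can be cut off, so we can cancel this by moving $f_1$ through ribbons. After shrinking the tubes, we may thus assume that $f_t$ is independent of $t$ inside them. By flexibility, applied outside the tubes, we may also assume that $f_0$ and $f_1$ induce the same characteristic foliation on $F$.

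Apply the modification of Subsection~\ref{ss:ribbons} inside the tubes. We obtain convex surfaces $F_0,F_1\subset X$ with dividing set $\Gamma_0$. The isotopy $f_t$ extends to an ambient isotopy supported outside the tubes. Let $g_1$ be its time--one map, which takes $F_0$ to $F_1$.

The structures $\xi$ and $g_1^*\xi$ on $X$ are isotopic rel boundary, and they induce the same foliation on $F_0$. By Theorem~\ref{t:glue}, they are isotopic on $X$ cut along $F_0$. Gray's theorem then gives a diffeomorphism $h$, isotopic to the identity rel $F_0\cup\partial X$, with $h^*g_1^*\xi=\xi$. Extend $g=g_1h$ over $N(T)$ by the identity.

This contactomorphism satisfies $g\circ f_0=f_1$ on the part of the ribbon outside the tubes. Each ribbon shrinks onto that part through ribbons, so the first statement follows. The second follows because a coorientation preserving contactomorphism of $(S^3,\xist)$ is contact isotopic to the identity \cite{El}.
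\end{proof}

\begin{rem}
Theorem~\ref{t:normal} applies to every transverse link with tight complement and $\sln(T)=-\chi(F)$, whether or not it bounds a ribbon. It singles out a canonical convex position for $F$, and $F$ is isotopic to a ribbon exactly when this position has no annuli. The problem of removing the annuli is closely related to \cite[Conjecture~2]{IK}. We do not treat it in general, but we solve it for Whitehead doubles in the next section.
\end{rem}

\section{Transverse Whitehead doubles in $(S^3,\xist)$}\label{s:doubles}

\subsection{The pattern}

Let $F$ be a one--holed torus, with simple closed curves $\ell$ and $u$ satisfying $\ell\cdot u=1$. Let $a$ be an essential arc which is disjoint from $\ell$ and meets $u$ once. Write $\tau_c$ for the right--handed Dehn twist along a curve $c$.

The open book $(F,\tau_u)$ is a positive stabilization of the annulus with trivial monodromy, so it supports the tight structure on $S^1\times S^2$. Let $\cR$ be a page. Its complement contains the product disk $\Delta=a\times[0,1]$, which meets the two sides of $\cR$ in $a$ and $a'=\tau_u(a)$ and has a single dividing arc. Let $\cN$ be a standard neighbourhood of $\cR\cup\Delta$.

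The complement of $\cN$ is a standard neighbourhood of the Legendrian realization of $\ell$ on another page, and this knot is isotopic to $S^1\times\{\mathrm{pt}\}$. So $\cN$ is a tight solid torus with two longitudinal dividing curves. It is a standard neighbourhood of $L_\ell(\cR)$, and $\partial\cR\subset\cN$ is the Whitehead pattern with positive clasp.

Given an oriented Legendrian knot $L\subset S^3$, identify $\cN$ with a standard neighbourhood of $L$, so that $L_\ell(\cR)$ corresponds to $L$. Let $R_L$ be the image of $\cR$, and set $W(L)=\partial R_L$. As for any satellite \cite{EV}, the transverse isotopy class of $W(L)$ depends only on the Legendrian isotopy class of $L$.

It does not depend on the orientation of $L$ either. The hyperelliptic involution of $F$ commutes with $\tau_u$ and preserves $a$. It therefore induces a contactomorphism of $(\cN,\cR)$, and this reverses $\ell$.

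\begin{prop}\label{p:inj}
If $W(L_0)$ and $W(L_1)$ are transversely isotopic, then $L_0$ and $L_1$ are Legendrian isotopic as unoriented knots.
\end{prop}

\begin{proof}
After a contact isotopy we have $W(L_0)=W(L_1)=T$. Write $R_i=R_{L_i}$, and let $N_i$ be the corresponding neighbourhood of $L_i$.

Suppose that one of the $L_i$ is knotted. Twist knots have no essential tori, so both are knotted. The exterior of the Whitehead link is hyperbolic. Hence each $\partial N_i$ is the JSJ torus of the exterior of $T$ which bounds the piece next to $T$. So there is a smooth isotopy, fixed near $T$, which takes $N_0$ to $N_1$.

Next, $\cR$ is the only genus one Seifert surface of $\partial\cR$ in $\cN$, up to isotopy (compare \cite{Wh}). Indeed, by connectedness of the Kakimizu complex \cite{PS} it suffices to consider a surface whose interior is disjoint from $\cR$. We can isotope it to meet $\Delta$ in one arc. Cutting along $\Delta$ turns it into an incompressible annulus in $T^2\times[0,1]$ with both boundary curves on the same torus. This annulus is boundary parallel, so the surface is parallel to $\cR$.

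Thus there is a smooth isotopy preserving $T$ which takes $(N_0,R_0)$ to $(N_1,R_1)$. The curve $\ell$ is the only essential simple closed curve on the front side of $\cR$ which is homotopic into $\partial\cN$ in the complement of $\cR$. So the isotopy takes $\ell$ to $\pm\ell$, and Corollary~\ref{c:curves} applies.

Suppose now that $L_0$ and $L_1$ are unknots. The Alexander polynomial of $T$ determines their common Thurston--Bennequin number. A twist knot has a unique genus one Seifert surface \cite{HT}, so Corollary~\ref{c:curves} applies to $R_0$ and $R_1$.

The rotation number of $L_c(R_i)$ is the winding number of $c$ with respect to a trivialization of $TR_i$. On a one--holed torus, this depends linearly on the homology class of the non--separating curve $c$. It vanishes on $u$, which is an unknot with $\tb=-1$. So the greatest common divisor of these rotation numbers is $|\rot(L_i)|$. Hence $|\rot(L_0)|=|\rot(L_1)|$, and the classification of Legendrian unknots \cite{EF} completes the proof.
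\end{proof}

\subsection{Doubles of maximal self--linking number}

Bypasses along a product disk were used in a similar way in \cite{HKMhyp,EVHM}.

\begin{prop}\label{p:surj}
Every transverse representative $T$ of $D(K,t)$ with $\sln(T)=1$ is $W(L)$ for some Legendrian representative $L$ of $K$ with $\tb(L)=t$.
\end{prop}

\begin{proof}
The knot $T$ is the image of $\partial\cR$ under a smooth embedding of $\cN$. This provides a genus one Seifert surface $F$ and a product disk $\Delta$. Since $\sln(T)=-\chi(F)$, the contact structure on the exterior of $T$ is extremal. Isotope $F$ so that it gives a reduced state, with dividing set $\Gamma$. We claim that $\Gamma=\Gamma_0$.

Suppose not. Every essential closed curve meets $a$ or $a'$, so Lemma~\ref{l:disk} gives $i(a,\Gamma)=i(a',\Gamma)>0$. By that lemma and (B5), there are two bypasses $D_1,D_2\subset\Delta$, centred at the two points of $m\cap\partial\Delta$. The attaching arc of $D_j$ starts at the first point where $a$ meets a closed curve of $\Gamma$, counted from the $j$th end of $a$. It passes over $\partial N(T)$, and it ends at the corresponding first point of $a'$. Let $h_j$ be the other Legendrian boundary arc of $D_j$.

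We are free to choose $a$ and $a'$ within their isotopy classes, as long as they are in minimal position. Suppose that they agree in $F$ near the ends of the $h_j$. We can make these common segments Legendrian before realizing the rest of $\partial\Delta$. Then the arcs $h_j$ join up across $F$ into closed Legendrian curves. By (B5), such a curve has twisting number zero relative to the annulus formed by the $D_j$, which connects it to a curve on $\partial N(T)$. We show that this always contradicts Bennequin's inequality.

\emph{Case 1: $\Gamma$ has a closed curve parallel to $\partial F$, or its closed curves are parallel to $u$.} Then $\tau_u$ can be supported beyond the first intersection points, and we may take $a=a'$ up to and near these points. The arc $h_1$ closes up to a meridian of $T$. This is a Legendrian unknot with $\tb=0$, which is impossible.

\emph{Case 2: otherwise.} The closed curves of $\Gamma$ are parallel to a curve $c=x\ell+yu$ with $x\ne0$. The arcs $a$ and $a'$ are parallel to $\ell$ and $\ell-u$, so $i(a,\Gamma)=i(a',\Gamma)$ gives $|y|=|x+y|$. Hence $c=u-2\ell=\tau_\ell^{-2}(u)$, up to sign.

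Let $H=(\tau_\ell\tau_u)^3$. This mapping class is the hyperelliptic involution outside a collar of $\partial F$, and a right--handed half twist in the collar. It is central and equals $(\tau_u\tau_\ell^2)^2$, so
\[
H=\tau_\ell^{-2}H\tau_\ell^{2}=\tau_c\,\tau_u\,\tau_\ell^4 .
\]
Since $\tau_\ell$ fixes $a$, we get $a'=\tau_u(a)=\tau_c^{-1}H(a)$.

Choose the involution to preserve $a$ and the closed curves of $\Gamma$, and support $\tau_c$ inside a negative annulus. Outside the collar, the initial segment of $a'$ at each end then agrees with the initial segment of $a$ at the opposite end. So $h_1\cup h_2$ is a closed Legendrian curve. The annulus $D_1\cup D_2$ connects it to a closed orbit, near the binding, of the order two suspension flow associated with $H$.

This orbit is homologous to one longitude plus two meridians of $T$. (For the sign, compare with the right--handed trefoil. Its monodromy $\tau_\ell\tau_u$ has closed orbits of slope $+6$, and $H$ is the cube of this monodromy.) Thus $h_1\cup h_2$ is smoothly isotopic to $T$ and has $\tb=2$. This is impossible for a knot of genus at most one.

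Hence $\Gamma=\Gamma_0$, and $\Delta$ has a single dividing arc. These are also the dividing sets in the model. By flexibility, a neighbourhood of $N(T)\cup F\cup\Delta$ is the image of a contact embedding of $\cN$ which takes $\partial\cR$ to $T$. The image $L$ of $L_\ell(\cR)$ represents $K$, and its contact framing is the framing $t$ induced by $F$. So $T=W(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:double}]
Combine Propositions~\ref{p:inj} and~\ref{p:surj}.
\end{proof}

There are $\lceil m/2\rceil$ unoriented Legendrian unknots with $\tb=-m$, and their doubles represent the twist knot called $E_{2m-1}$ in \cite{OS}. So the lower bound $\lceil(2m-1)/4\rceil=\lceil m/2\rceil$ of that paper is the exact count, in agreement with \cite{ENV}.

\begin{proof}[Proof of Corollary~\ref{c:floer}]
Let $p=2N+1$. The negative $(2,p)$ torus knot has Legendrian representatives $\Lambda_r$ with maximal Thurston--Bennequin number $-2p$ and rotation number $r$, for every odd $r$ with $|r|\le p-2$ \cite{EH1}. Consider
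\[
L_r=\Lambda_r\#\Lambda_{-r},\qquad r=1,3,\dots,p-2 .
\]
These $N$ knots represent the same knot type $K$, of genus $p-1$, and have $\tb=1-4p$ and $\rot=0$. By \cite{EH2}, a representative of $K$ with maximal $\tb$ determines the unordered pair of its summands. So the $L_r$ are pairwise non--isotopic, even as unoriented knots. By Theorem~\ref{t:double}, the transverse knots $W(L_r)$ are pairwise non--isotopic.

For either orientation of $L_r$, the Legendrian invariant in $\mathrm{HFK}^-(-S^3,K)$ is non--zero \cite{LOSS}. By the grading formula of \cite{OS}, it lies in Alexander grading $1-2p<-g(K)$. In this grading the group is $\mathbb Z/2\mathbb Z$, so the invariants do not depend on $r$.

Golla \cite{Go} proved that the sutured contact class of the exterior of a Legendrian knot in $S^3$ is determined by its invariants in $\mathrm{HFK}^-$ for the two orientations. Hence the exteriors of the $L_r$ have the same contact class. The exterior of $W(L_r)$ is obtained from that of $L_r$ by attaching the complement of $N(\partial\cR)$ in $\cN$, which does not depend on $r$. The gluing map of \cite{HKMtqft} preserves contact classes, so the exteriors of the $W(L_r)$ have the same contact class as well.
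\end{proof}

\end{document}
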